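\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}[dfn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{question}[dfn]{Question}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\P{{\mathbb P}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\La{\Lambda}
\def\Si{\Sigma}
\def\eps{\epsilon}
\def\sm{\smallsetminus}
\def\SxS{(S^2\times S^2)}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\pr}{\operatorname{pr}}
\renewcommand{\Im}{\operatorname{Im}}
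\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The homeomorphism problem for projective surfaces]{On the homeomorphism problem for complex projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Markov's theorem for smooth complex projective surfaces: no algorithm decides whether two of them are homeomorphic. The same holds for closed Einstein 4-manifolds. We also show that the isomorphism problem for K\"ahler groups and the diffeomorphism problem for smooth projective threefolds are unsolvable.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that smooth complex projective surfaces admit no algorithmic topological classification. For arbitrary closed 4-manifolds this is a theorem of Markov \cite{Ma}; see \cite{FHK} for an exposition and \cite{KLR} for recent refinements. Markov's proof uses two features of 4-manifolds: their fundamental groups are arbitrary, and one can perform surgery on them. Projective surfaces have neither feature. Their fundamental groups are strongly constrained \cite{ABCKT}, and surgery does not preserve the class. We will see that the theorem holds for them nevertheless.

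The input of our construction is a {\em solution group} $G$, a finite presentation of a special kind with a distinguished generator $J$ (see \S\ref{sec:coxeter}). Slofstra \cite{Sl} proved that no algorithm decides whether $J=1$ in $G$. Here is our main result.

\begin{thm}\label{main}
There is an algorithm which, given a solution group $G$, returns equations with algebraic coefficients for two smooth connected complex projective surfaces $T, T'$ such that:

1. The canonical classes of $T$ and $T'$ are ample.

2. $\pi_1(T')$ is isomorphic to a torsion-free cocompact lattice in $PU(2,1)$.

3. If $J=1$, then there is an orientation-preserving homeomorphism $T\to T'$.

4. If $J\ne 1$, then $\pi_1(T)$ contains an element of order $2$.
\end{thm}

\begin{cor}\label{cor:main}
Fix $d\ge 2$. For each of the following properties, no algorithm decides whether two given smooth complex projective varieties of dimension $d$, with ample canonical classes, have that property:

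1. They are homeomorphic.

2. They are homotopy equivalent.

3. Their fundamental groups are isomorphic.

4. (For $d\ge 3$.) They are diffeomorphic.

In particular, the isomorphism problem is unsolvable for finite presentations of K\"ahler groups.
\end{cor}

Curves are classified by their genus, so the bound $d\ge 2$ is sharp.

LeBrun \cite{Le} recently asked whether the fundamental groups of Einstein 4-manifolds are special enough to escape the undecidability that affects general 4-manifolds. They are not:

\begin{cor}\label{cor:einstein}
The homeomorphism problem, and the isomorphism problem for fundamental groups, are unsolvable in the class of closed (triangulated) 4-manifolds which admit an Einstein metric.
\end{cor}

The starting point of the proof is an idea of Kapovich and Millson \cite{KM}. They encode a problem in a Coxeter group attached to an arrangement of points and lines. Following Panov and Petrunin \cite{PP}, they then reach this group from a very restricted class, that of 3-manifold and hyperbolic 3-orbifold groups, by {\em killing involutions} located at singular points. We move this device to the complex hyperbolic plane. Our involutions are meridians of complex geodesics, and their products are killed at the points where the geodesics meet. This is an algebraic operation: one blows up the point and puts no orbifold structure on the exceptional curve. Changing the set of killed points gives two surfaces with the same Chern numbers, which are stably diffeomorphic exactly when $J=1$. The second half of the proof removes the word ``stably''. We compute a number of copies of $S^2\times S^2$ which suffices if $J=1$, without knowing whether $J=1$, and then find that many copies inside a branched double cover.

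\begin{rem}
The conclusion of \cite{KM} is false for projective varieties, whose representation schemes have at worst quadratic singularities at unitary representations \cite{GoM}. Only the method of killing involutions carries over.
\end{rem}

\begin{rem}
Several other ideas are borrowed. Branching along totally geodesic divisors as a source of projective groups goes back to Mostow and Siu \cite{MS} and Toledo \cite{To}; see also \cite{ACT, ST}. Proposition \ref{prop:groups} is a variant of the Adian--Rabin construction \cite{Ra}. The passage from orbifolds to surfaces is a form of the Godeaux--Serre construction \cite{Se}. Surgery on circles which may or may not be null-homotopic comes from \cite{Ma}, and cutting an algebraic surface into pieces by degenerating it comes from \cite{MM}.
\end{rem}

\section{Preliminaries}

\subsection{Algorithms}\label{sec:alg}

Varieties are given by homogeneous equations over $\overline\Q\subset \C$, and semialgebraic sets by inequalities with real algebraic coefficients. First-order statements about such sets are decidable, and a compact semialgebraic set can be triangulated algorithmically, compatibly with finitely many semialgebraic subsets \cite{BPR}. In particular, presentations of fundamental groups are computable.

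For a smooth variety with a smooth subvariety, the resulting PL pair is the one underlying the smooth pair, by uniqueness of semialgebraic triangulations \cite{SY}. In dimension four the smooth and PL classifications agree, also for pairs consisting of a 4-manifold and a locally flat surface \cite{HM, Wa}.

We call a statement {\em verifiable} if, whenever it is true, it has a finite witness which an algorithm can check. Examples are the triviality of a word in a finitely presented group, the isomorphism of two such groups, the PL equivalence of two finite simplicial pairs, and the ampleness of a line bundle.

\subsection{Curves on surfaces}

We will use two forms of the Lefschetz theorem, see \cite[Part II, \S 1.2]{GM} and \cite[Theorem 1.1]{FL}.

\begin{thm}\label{thm:lef}
Let $U$ be a smooth connected quasiprojective variety.

1. Suppose that $U\subset \P^r$ and that the surface $U'$ is the intersection of $U$ with a general linear subspace. Then $\pi_1(U')\to\pi_1(U)$ is bijective and $\pi_2(U')\to \pi_2(U)$ is surjective.

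2. Suppose that a morphism $U\to\P^r$ has image of dimension $\ge 2$, and that $U'$ is the preimage of a general hyperplane. Then $U'$ is connected and $\pi_1(U')\to\pi_1(U)$ is surjective.
\end{thm}

The next lemma is well known, cf. \cite{No}.

\begin{lem}\label{lem:central}
Let $F$ be a smooth curve on a smooth connected projective surface $S$, such that $F^2>0$ and $|F|$ has no base points. Then:

1. The kernel of $\pi_1(S\sm F)\to \pi_1(S)$ is generated by a meridian of $F$, and this meridian is central.

2. If $T\to S$ is a double cover branched along $F$, then $\pi_1(T)\cong\pi_1(S)$.
\end{lem}
\begin{proof}
1. The curve $F$ is connected by the Hodge index theorem. Let $U$ be its tubular neighborhood. A general member of $|F|$ close to $F$ lies in $U$, so $\pi_1(U\sm F)\to\pi_1(S\sm F)$ is onto by Theorem \ref{thm:lef}(2). The meridian $\mu$ is central in $\pi_1(U\sm F)$, and it normally generates the kernel.

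2. The group $\pi_1(T)$ is the quotient by $\langle\mu^2\rangle$ of an index two subgroup of $\pi_1(S\sm F)$ which does not contain $\mu$.
\end{proof}

\begin{dfn}
A {\em polarized surface} is a pair $(S,F)$ as in Lemma \ref{lem:central} with $K_S$ ample. Its {\em exterior} is the complement of an open tubular neighborhood of $F$.
\end{dfn}

\subsection{Four-manifolds}

Manifolds and surfaces in them are oriented, and all equivalences preserve orientations. Connected sums and surgeries on a pair $(S,F)$ are performed away from $F$. An {\em odd sphere} in a 4-manifold is a map from $S^2$ whose homology class has odd self-intersection. One exists exactly when the universal cover is not spin.

Surgery on a null-homotopic circle amounts to a connected sum with one of the two $S^2$-bundles over $S^2$. In the presence of an odd sphere the result is always the connected sum with $S^2\times S^2$, because sweeping the circle over that sphere interchanges its two framings; see \cite[\S 5.2]{GS}.

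The following is \cite[Theorem 2]{Kr} for the normal 1-type $K\times BSO$, whose fourth bordism group is $\Z\oplus H_4(K;\Z)$.

\begin{thm}[Kreck]\label{thm:kreck}
Let $A,A'$ be compact connected smooth 4-manifolds containing odd spheres. Suppose that they are equipped with maps to an aspherical complex $K$ which induce isomorphisms on $\pi_1$ and agree under a diffeomorphism $\phi:\partial A\to\partial A'$. Suppose that $A\cup_\phi(-A')$ has signature zero and represents zero in $H_4(K;\Z)$. Then, for some $k,k'$, the map $\phi$ extends to a diffeomorphism
$$A\# k\SxS\to A'\# k'\SxS.$$
\end{thm}

Let $\Phi$ be the compact Milnor fiber of $y^2+t^3+x^7$. It is simply connected, its boundary is a homology sphere, and its intersection form is the sum of $-E_8$ and two hyperbolic planes. Freedman's theory splits off a hyperbolic plane topologically \cite[Chapter 10]{FQ}:

\begin{thm}[Freedman]\label{thm:freedman}
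The manifold $\Phi$ is homeomorphic to $\Phi_0\#\SxS$ for some compact topological manifold $\Phi_0$.
\end{thm}

\section{Coxeter groups modulo involutions}\label{sec:coxeter}

A {\em system of triples} $\cP=(I;\tau_1,\ldots,\tau_n)$ is a finite set $I$ with a list of three-element subsets, repetitions allowed. It defines a right-angled Coxeter group $W$, generated by involutions $x_i$, $i\in I$, where $x_i$ and $x_j$ commute if $i,j$ lie in a common triple. Each triple $\tau_s=\{i,j,k\}$ gives an involution $\theta_s=x_ix_jx_k$. For $\Theta\subset\{1,\ldots,n\}$ set
$$
L(\cP,\Theta):=W/\nc{\theta_s: s\in\Theta}.
$$
When all the $\theta_s$ are killed we write $L(\cP)$. In this case the commutation relations follow from the others.

We call $\cP$ {\em faithful} if every generator is nontrivial in $L(\cP)$; then every triple generates a copy of $\Z_2^2$. We call $\cP$ {\em fragile} if each single generator normally generates $L(\cP)$.

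\begin{lem}\label{lem:Q}
There is a faithful and fragile system $\cQ$ such that $L(\cQ)$ has three distinct, pairwise commuting generators whose product is a generator.
\end{lem}
\begin{proof}
Take a generator $x_a$ for each fixed-point-free involution $a$ of a set of $32$ elements, and take all triples $\{a,b,c\}$ with $ab=c$. This system is faithful, since $x_a\mapsto a$ is a homomorphism.

We now use the Mermin--Peres magic square \cite{Me}. Let $P$ be the central product of two dihedral groups of order $8$, and let $\zeta$ be its central involution. It is generated by involutions $a,b,c,d$ with $[a,d]=[b,c]=\zeta$, the other pairs commuting. Identify our set with $P$, acting on itself by translations. Each of the pairs
$$(a,b),\ (c,d),\ (ab,cd),\ (a,c),\ (b,d),\ (ac,bd),\ (abcd,acbd)$$
consists of distinct commuting involutions, and the last pair has product $\zeta$. Hence
$$
x_\zeta=(x_ax_bx_cx_d)(x_ax_cx_bx_d)^{-1}\in\nc{x_b}.
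$$
The elements $b,\zeta$ lie in a common triple. All free actions of $\Z_2^2$ on our set are conjugate, so the symmetric group acts transitively on ordered triples. Therefore, in every triple, each generator lies in the normal closure of each of the others.

Let $\cQ$ be the connected component of the system which contains $\zeta$. Its group is a free factor of the whole group, so $\cQ$ is faithful and fragile. Finally, $x_a,x_b,x_\zeta$ commute and have product $x_{ab\zeta}$.
\end{proof}

A {\em solution group} $G$ is given by a finite set of generators containing an element $J$, a finite family of subsets $U_v\ni J$ which cover this set, and a word $r_v$ in each $U_v$. The relations say that the generators have square $1$, that the elements of each $U_v$ commute, and that $r_v=1$. The following is \cite[Corollary 3.3]{Sl}, stated in terms of groups.

\begin{thm}[Slofstra]\label{thm:slofstra}
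No algorithm decides whether $J=1$ in a given solution group.
\end{thm}

\begin{prop}\label{prop:groups}
Given a solution group $G$, one can compute a system $\cP=(I;\tau_1,\ldots,\tau_n)$ such that the sets
$$\Theta=\{1,\ldots,n\}\sm\{n\},\qquad \Theta'=\{1,\ldots,n\}\sm\{n-1\}$$
satisfy:

1. $L(\cP,\Theta')$ is trivial.

2. If $J=1$, then $L(\cP,\Theta)$ is trivial.

3. If $J\ne1$, then every generator is nontrivial in $L(\cP,\Theta)$.
\end{prop}
\begin{proof}
We first present $G\times\Z_2^2$ by triples. Let $V_v$ be the span of $U_v$ in the $\Z_2$-vector space whose basis is the set of generators of $G$, and regard $r_v$ as an element of $V_v$. Let $c_1,c_2,c_3$ be the nontrivial elements of $\Z_2^2$. Take generators $y_{a,j}$ for $a\in\bigcup V_v$ and $j=1,2,3$, and the triples
$$
\{y_{a,1},y_{a',2},y_{a'',3}\},\qquad a,a',a''\in V_v,\quad a+a'+a''\in\{0,r_v\}.
$$
The elements $y_{0,j}$ satisfy the relations of the $c_j$. They are central, since each generator commutes with two of them. The element $g_a=y_{a,j}y_{0,j}$ does not depend on $j$, and the remaining relations read $g_ag_{a'}=g_{a+a'}$ on each $V_v$, and $g_{r_v}=1$. So the group is $G\times\Z_2^2$, with $y_{a,j}=(g_a,c_j)\ne1$.

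Add a generator $y$ and the triple $\{y,y_{0,1},y_{J,1}\}$. This does not change the group, and $y=J$. The resulting system is connected, and it is faithful if $J\ne 1$.

To each triple of this system attach a new copy of $\cQ$, identifying the triple with a fixed triple of $\cQ$. Call the result $\cP_0$. In every triple of $\cP_0$ each generator lies in the normal closure of each of the others. Since $\cP_0$ is connected, it is fragile. Hence $L(\cP_0)=1$ if $J=1$. If $J\ne1$, then $L(\cP_0)$ is an iterated amalgam of $G\times\Z_2^2$ with copies of $L(\cQ)$ over subgroups $\Z_2^2$, so $\cP_0$ is faithful.

To obtain $\cP$, append two triples to $\cP_0$. The triple $\tau_{n-1}$ repeats $\tau_1$. The triple $\tau_n$ consists of the three commuting generators of Lemma \ref{lem:Q} in one copy of $\cQ$. Then $L(\cP,\Theta)=L(\cP_0)$. The group $L(\cP,\Theta')$ is the quotient of $L(\cP_0)$ by a generator, so it is trivial.
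\end{proof}

\section{A universality theorem for arrangements}

Let $X$ be the complex hyperbolic plane, realized as the set of negative lines of the Hermitian form
$$
h=|v_1|^2+|v_2|^2-\sqrt2\,|v_0|^2
$$
over the field $E=\Q(\sqrt2,i)$. A {\em line} in $X$ is a complex geodesic, that is, a nonempty intersection of $X$ with a projective line. It is {\em rational} if the projective line is defined over $E$. An {\em arrangement} $\cB$ is a locally finite set of lines; we also write $\cB$ for their union.

For a multiple point $q$ of $\cB$, let $z_q$ be a small loop around $q$ in a general line through $q$. It is central in the local fundamental group of $X\sm\cB$ at $q$, and it is a product of meridians, one for each line through $q$. Given a set $Z$ of multiple points, let $\La(\cB,Z)$ be the quotient of $\pi_1(X\sm\cB)$ by the relations
\begin{equation}\label{eq:rel}
\mu^2=1\ \text{ for all meridians }\mu,\qquad z_q^2=1\ \text{ for all }q,\qquad z_q=1\ \text{ for }q\in Z.
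\end{equation}
We write $\La_B(\cB,Z)$ when $X$ is replaced by an open ball $B\subset X$.

At a double point the first two kinds of relations reduce the local group to $\Z_2^2$. At a triple point they reduce it to $\Z_2^3$: if $z_q=abc$, then $ab=z_qc$ has square $1$, so $a$ and $b$ commute. The last relation then kills the product of the two or three meridians.

\begin{thm}\label{thm:arr}
Given $\cP=(I;\tau_1,\ldots,\tau_n)$, one can compute a finite arrangement $\cA$ of rational lines, a surjective labelling $\ell\mapsto i(\ell)$ of its lines by $I$, and a compact set $K\subset X$ meeting every line and containing the multiple points, with the following properties.

1. No two lines share a point at infinity. The multiple points are triple points $p_1,\ldots,p_n$ and some double points.

2. For $\Theta\subset\{1,\ldots,n\}$, let $Z(\Theta)$ consist of the double points and the points $p_s$, $s\in\Theta$. Let $B$ be $X$ or an open ball containing $K$. For suitable meridians $\mu_\ell$, the rule $x_{i(\ell)}\mapsto\mu_\ell$ defines a homomorphism
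$$\iota: L(\cP,\Theta)\to\La_B(\cA,Z(\Theta)).$$

3. For $B=X$ the homomorphism $\iota$ has a left inverse.
\end{thm}

\begin{proof}
By a projective transformation with algebraic coefficients, identify $X$ with the convex domain $\{(z,w)\in\C^2:\Im w>|z|^2\}$. For $a\in\C$, $t\in\R$ and $r>0$, set
$$
f(z)=2i\bar az+t+i(r^2-|a|^2),\quad\text{so that}\quad \Im f(z)-|z|^2=r^2-|z-a|^2.
$$
The graph of $f$ over the disk $|z-a|<r$ is a line $\ell$. We call $(a,f(a))$ its {\em center}. Its {\em shadow} is the compact set of points $(z,f(z)-is)$, $s\ge0$, which lie in the closure of $X$. Our arrangement will satisfy two conditions:

(a) Lines which are disjoint in $X$ have disjoint shadows.

(b) Let $p$ be a multiple point on $\ell$. The straight segment from the center of $\ell$ to $p$ meets the shadow of another line $\ell'$ at most in $p$, and does so only if $p\in\ell'$.

\medskip
{\bf Step 1 (A periodic arrangement).} Let $\omega=e^{\pi i/3}$ and $r^2=1/2$, and let $a$ range over the triangular lattice $\Z[\omega]$. Two neighbors $a,a'$ lie in a unique {\em upward} triangle, that is, a translate of $\{0,1,\omega\}$. Let $q$ be its centroid, and put $c(a,a')=2\Im\big(\overline{(a'-a)}\,q\big)$. The functions $f,f'$ with parameters $(a,t)$, $(a',t')$ satisfy
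\begin{equation}\label{eq:diff}
f'(z)-f(z)=2i\,\overline{(a'-a)}\,(z-q)+t'-t-c(a,a').
\end{equation}
The sum of $c$ around an upward triangle is $0$. Around a downward triangle it is $\pm2\sqrt3$. Indeed, the sum is invariant under translations. If the triangle $a_1a_2a_3$ is centered at $0$, then $q=-a_3$ for the side $a_1a_2$, and each side, taken counterclockwise, contributes $-2/\sqrt3$.

So there are numbers $t_a$ with $t_{a'}-t_a\equiv c(a,a')$ modulo $2\sqrt3$. Let $\cH$ consist of the lines with $a\in\Z[\omega]$ and $t\in t_a+2\sqrt3\,\Z$.

Consider two lines of $\cH$. If their shadows meet, then $\Re f=\Re f'$ at a common point of the two closed disks. This is impossible if $a=a'$, and also if $|a-a'|\ge\sqrt3>2r$. If $a,a'$ are neighbors, the first term in \eqref{eq:diff} has modulus at most $4r<2\sqrt3$ on the disks. Hence $t'-t=c(a,a')$, and then the lines meet over $q$, which lies in both open disks. This proves (a).

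We also see that the intersection graph of $\cH$ is an infinite cyclic cover of the graph of the triangular lattice. An upward triangle lifts to triples of concurrent lines, and these give all the multiple points. The preimage of a downward triangle is a single bi-infinite path.

To check (b), let $p$ lie over $q$. The segment $[a,q]$ lies in the Voronoi cell of $a$. For any other line of $\cH$ we therefore have, on this segment,
$$\Im(f'-f)=|z-a|^2-|z-a'|^2\le0.$$
So a point of $\ell$ over $[a,q]$ lies in the shadow of $\ell'$ only if it lies on $\ell'$. This forces $a'\ne a$ and $z=q$.

\medskip
{\bf Step 2 (A finite subarrangement).} Write $(u,v)$ for $u+v\omega$, so that neighbors differ by $\pm(1,0)$, $\pm(0,1)$ or $\pm(1,-1)$. Identify $I$ with a set of integers. To $i\in I$ assign the downward triangle
$$P_i=\{(5i,3),(5i,4),(5i-1,4)\},$$
and to a triple $\tau=\{i<j<k\}$ assign the set
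$$
Y_\tau=\{(u,0):5i<u\le5k\}\cup\{(5l,v): l\in\tau,\ v=1,2\}.
$$
The graph spanned by $Y_\tau$ is the upward triangle $\{(5j,0),(5j+1,0),(5j,1)\}$ with a path attached at each vertex. These paths end at the points $(5l,2)$, $l\in\tau$. The only edges between $Y_\tau$ and $\bigcup P_i$ join $(5l,2)$ to $(5l,3)$, and there are no edges between different $P_i$.

Lift each $Y_{\tau_s}$ isomorphically to $\cH$. Using deck transformations, make the $n$ lifts pairwise disjoint and non-adjacent. In the path over $P_i$ choose a finite subpath, with at least two vertices, which contains all vertices adjacent to these lifts. Let $\cA$ consist of the chosen lines.

This arrangement has one triple point $p_s$ for each $\tau_s$, and each line contains at most one triple point. The equivalence relation on lines generated by meeting at a double point has one class for each $i\in I$. This defines the labels, and the lines through $p_s$ have the labels in $\tau_s$.

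\medskip
{\bf Step 3 (Rationality).} Move each $p_s$ to a nearby $E$-rational point. Then move each line to a nearby rational line, keeping its triple point, if any. Condition (a) and the pattern of intersections persist, by compactness of the shadows. So does (b) for the lines $\ell'$ not containing $p$. For $\ell'\ni p$, the function $f'-f$ is linear in $z-q$, so (b) follows from the open condition $\Im(f'-f)(a)<0$.

All these conditions are decidable, so a rational arrangement satisfying them can be found by search. Part 1 follows from (a) and the fact that two projective lines meet only once.

\medskip
{\bf Step 4 (The homomorphisms).} The convex set $X_1=\{\Im w\ge|z|^2+1\}$ misses all shadows. Join each point of each segment in (b) to the boundary of $X_1$ by going vertically upward, in the direction $(0,i)$. Let $K$ be the convex hull of these vertical segments. We use the convex set $K\cap X_1$ as the base point.

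If $y\in\ell$ lies in no other shadow, the vertical segment above $y$ meets no other line and defines a meridian of $\ell$. By (b) we get the same meridian $\mu_\ell$ from the center of $\ell$ and from all points $y\ne p$ of the segment to a multiple point $p$. Take $y$ close to $p$. We see that the meridians $\mu_\ell$, $\ell\ni p$, are local meridians in one copy of the local group at $p$, namely the one based by the vertical segment above $p$.

By the description of the local groups, the two meridians at a double point are equal in $\La_B$. The three meridians at $p_s$ commute, and their product is $1$ if $s\in\Theta$. This proves Part 2.

To a generic loop in $X\sm\cA$ assign the product, in order, of the generators $x_{i(\ell)}$ over its crossings with the shadows. Near a point of $X\sm\cA$, each shadow through that point is a real hyperplane. By (a), the corresponding generators commute, and they have square $1$. So the product is a homotopy invariant, and we get a homomorphism $\pi_1(X\sm\cA)\to L(\cP,\Theta)$ with $\mu_\ell\mapsto x_{i(\ell)}$.

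By (b), the only shadows near a multiple point $p$ are those of the lines through $p$. Hence $z_p$ goes to the product of their generators, and the relations \eqref{eq:rel} are respected. This proves Part 3.
\end{proof}

\section{Orbifold groups of ball quotients}\label{sec:ball}

\subsection{The choice of a lattice}

Let $\cA$ and $K$ be as in Theorem \ref{thm:arr}. The nearest-point projection $\pr_\ell:X\to\ell$ to a line is a $1$-Lipschitz disk bundle. Since $X$ is Gromov hyperbolic, there is a constant $\kappa$ such that the geodesic $[x,y]$ passes within $\kappa$ of $\ell$ whenever $d(\pr_\ell x,\pr_\ell y)>\kappa$.

For distinct $\ell,\ell'\in\cA$ the set $\pr_\ell(\ell')$ is bounded, as the lines share no point at infinity. Fix an algebraic point $o\in X$. Compute $R\ge\kappa$ such that the ball $B=B(o,R)$ contains $K$ and all these projections.

Let $\Ga_0=U(h,\cO_E)$. The Galois conjugate of $h$ under $\sqrt2\mapsto-\sqrt2$ is definite, so $\Ga_0$ is a cocompact lattice in $U(2,1)$. Write each $\ell\in\cA$ as $e_\ell^\perp$ with $e_\ell\in\cO_E^3$. Consider two sets:

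(i) the elements of $\Ga_0$ which move $o$ by at most $10R$;

(ii) the vectors $v\in\cO_E^3$ such that $v^\perp$ meets $B$ and $h(v)=h(e_\ell)$ for some $\ell\in\cA$.

\noindent Both are effectively bounded in every complex embedding of $E$. So they are finite and can be listed. Choose an integer $\nu\ge3$ such that reduction modulo $\nu$ is injective on each of them. Let $\Ga<\Ga_0$ be the principal congruence subgroup of level $\nu$. It is torsion-free, it acts freely on $X$, and
\begin{gather}
d(o,\ga o)>10R\quad\text{for all }\ga\in\Ga\sm\{1\},\label{eq:far}\\
\text{the only lines of $\Ga\cA$ which meet $B$ are those of $\cA$.}\label{eq:alone}
\end{gather}
For \eqref{eq:alone}, note that if $\ga\ell$ meets $B$, then $\ga e_\ell$ and $e_\ell$ are congruent members of the set (ii).

The finiteness of (ii), for larger balls, shows that $\Ga\cA$ is locally finite. Its image in the smooth projective surface $M=\Ga\backslash X$ is therefore an algebraic curve $D$, whose singularities are ordinary multiple points. The ball $B$ embeds in $M$, and we identify it with its image. We will need no information about the singular points of $D$ outside $B$.

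Let $\Pi(\Theta)$ be the quotient of $\pi_1(M\sm D)$ by the relations \eqref{eq:rel}, with $Z=Z(\Theta)$. There is an exact sequence
\begin{equation}\label{eq:ext}
1\to\La(\Ga\cA,\Ga Z)\to\Pi(\Theta)\to\Ga\to1.
\end{equation}

\begin{lem}\label{lem:compute}
Finite presentations of $\Ga$ and $\Pi(\Theta)$ can be computed.
\end{lem}
\begin{proof}
The group $\Ga_0$ is fixed. So the algorithm may use a finite generating set of $\Ga_0$, and a ball whose $\Ga_0$-translates cover $X$. Reducing the generators modulo $\nu$ gives coset representatives for $\Ga$, and hence a closed ball $P\supset B$ whose $\Ga$-translates cover $X$.

List the elements $\ga\in\Ga$ with $\ga P\cap P\ne\emptyset$. Apply them repeatedly to the lines of $\cA$, discarding the lines which miss $P$. Since lines are connected, this produces all the lines of $\Ga\cA$ which meet $P$.

Cover $P$ by finitely many small Euclidean balls, each disjoint from its $\Ga$-translates. Let $\beta_j\ge0$ be a continuous semialgebraic function which is positive exactly on the $j$-th ball. The functions $\sum_\ga\beta_j(\ga x)$ and $\sum_\ga\beta_j(\ga x)\,\ga x$ are semialgebraic on $P$, and together they embed $M$ in a Euclidean space. Now triangulate $M$ compatibly with $D$ and with small circles representing the meridians and the loops $z_q$.
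\end{proof}

\subsection{Collapse and survival}

\begin{prop}\label{prop:Pi}
1. There is a homomorphism $L(\cP,\Theta)\to\Pi(\Theta)$ whose image normally generates the kernel of $\Pi(\Theta)\to\Ga$.

2. If every generator is nontrivial in $L(\cP,\Theta)$, then $\Pi(\Theta)$ contains an element of order $2$.
\end{prop}

For the proof, consider the bipartite graph $\cG$ whose vertices are the elements of $\Ga$ and the lines of $\Ga\cA$, with $\ga$ joined to the lines of $\ga\cA$.

\begin{lem}\label{lem:forest}
If $\ell_0,\ga_1,\ell_1,\ldots,\ga_k,\ell_k$ is a path in $\cG$ without backtracking, and $k\ge1$, then
$$\pr_{\ell_0}(\ell_k)\subset B(\ga_1o,2R).$$
In particular $\ell_k\ne\ell_0$, so $\cG$ is a forest.
\end{lem}
\begin{proof}
For $k=1$ this holds, even with radius $R$, by the choice of $R$. Let $k>1$, let $x\in\ell_k$, and put $y=\pr_{\ell_0}x$. By induction $\pr_{\ell_1}x\in B(\ga_2o,2R)$, while $\pr_{\ell_1}y\in B(\ga_1o,R)$. By \eqref{eq:far} these points are more than $\kappa$ apart. So some point of $[x,y]$ lies within $\kappa$ of $\ell_1$. The projection of that point to $\ell_0$ is $y$. Hence $y$ lies within $\kappa$ of $\pr_{\ell_0}(\ell_1)\subset B(\ga_1o,R)$.
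\end{proof}

Call a finite nonempty set $\Si\subset\Ga$ {\em connected} if $\Si$ and the lines of $\Si\cA$ span a subtree of $\cG$. Put $\La_\Si=\La(\Si\cA,\Si Z)$.

\begin{lem}\label{lem:amalgam}
Suppose that every generator is nontrivial in $L(\cP,\Theta)$. Then, for connected $\Si$, every meridian has order exactly $2$ in $\La_\Si$.
\end{lem}
\begin{proof}
For $|\Si|=1$ this follows from Theorem \ref{thm:arr}(3). Otherwise choose a line $\ell$ adjacent to at least two elements of $\Si$, and let $\ga$ be one of them. Let $\Si_1$ be the part of $\Si$ which is reached from $\ell$ through $\ga$, and let $\Si_2=\Si\sm\Si_1$. Both sets are connected, and $\ell$ is the only line common to $\Si_1\cA$ and $\Si_2\cA$.

By Lemma \ref{lem:forest}, the other lines of $\Si_1\cA$ project into the compact disk $K_1=\ell\cap\overline B(\ga o,2R)$. The other lines of $\Si_2\cA$ project into a finite union $K_2$ of similar disks. All these disks are pairwise disjoint by \eqref{eq:far}. Hence $K_1$ is separated from $K_2$ by a properly embedded copy of $\R$ in $\ell$. Thickening it, write $\ell=U_1\cup U_2$, where $U_j\supset K_j$ are open disks and $U_1\cap U_2$ is a strip missing $K_1\cup K_2$.

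Apply the van Kampen theorem to the sets $\pr_\ell^{-1}(U_j)\sm\Si\cA$. Their intersection retracts to a meridian of $\ell$. The same decomposition, applied to $\Si_j\cA$ alone, shows that the $j$-th set has fundamental group $\pi_1(X\sm\Si_j\cA)$. Each of the relations \eqref{eq:rel} for $\Si\cA$ is a relation for one of the $\Si_j\cA$, and conversely. By induction the meridian of $\ell$ has order $2$ on both sides. Therefore
$$\La_\Si=\La_{\Si_1}\star_{\Z_2}\La_{\Si_2},$$
and both factors embed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Pi}]
1. By \eqref{eq:alone}, the inclusion $B\subset M$ induces a homomorphism $\La_B(\cA,Z)\to\Pi(\Theta)$. Compose it with $\iota$. The image is generated by meridians, and contains a meridian of every component of $D$. These normally generate the kernel.

2. By \eqref{eq:ext}, it suffices to show that a meridian $\mu$ of a line of $\cA$ is nontrivial in $\La(\Ga\cA,\Ga Z)$. Otherwise $\mu$ is a product, in $\pi_1(X\sm\Ga\cA)$, of conjugates of finitely many relators \eqref{eq:rel} and their inverses. Let $\cG_1$ be the component of $\cG$ containing $1\in\Ga$. Choose a connected set $\Si\ni1$ which contains every $\ga\in\cG_1$ for which a relator $z_q$, $q\in\ga Z$, was used. Consider the homomorphism
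$$\pi_1(X\sm\Ga\cA)\to\pi_1(X\sm\Si\cA)\to\La_\Si.$$

It kills the squares of all meridians. The image of any loop $z_q$ is trivial, or a meridian, or the loop $z_q$ of $\Si\cA$, according as no line, one line or several lines of $\Si\cA$ pass through $q$. So it kills $z_q^2$.

Finally, consider a relator $z_q$, $q\in\ga Z$, which was used. By \eqref{eq:alone}, all the lines through $q$ belong to $\ga\cA$. If $\ga\in\cG_1$, then $\ga\in\Si$ and $z_q$ is a relator of $\La_\Si$. If $\ga\notin\cG_1$, then no line of $\Si\cA$ passes through $q$. In both cases $z_q$ is killed. Thus $\mu=1$ in $\La_\Si$, contrary to Lemma \ref{lem:amalgam}.
\end{proof}

\section{From orbifolds to surfaces}

From now on $\cP,\Theta,\Theta'$ are those of Proposition \ref{prop:groups}. We set $L=L(\cP,\Theta)$ and $\Pi=\Pi(\Theta)$. The pair $(M,D)$ is the same for $\Theta$ and $\Theta'$. By Proposition \ref{prop:Pi}(1), the projection $\Pi(\Theta')\to\Ga$ is an isomorphism.

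Fix a smooth very ample curve $C\subset M$ which is transverse to $D$ and misses its singular points.

\begin{lem}\label{lem:twins}
There are polarized surfaces $(S,F)$, $(S',F')$ and morphisms $f:S\to M$, $f':S'\to M$, with $F=f^*C$ and $F'=f'^*C$, such that:

1. $\pi_1(S)\cong\Pi$ and $\pi_1(S')\cong\Ga$, compatibly with the maps to $\Ga$.

2. Both $S\sm F$ and $S'\sm F'$ contain odd spheres.

3. $S$ and $S'$ have the same Euler characteristic and signature.

4. There is a diffeomorphism $\phi:F\to F'$ such that $f'\circ\phi$ and $f$ are homotopic as maps $F\to C$.
\end{lem}
\begin{proof}
Let $\hat M$ be the blow-up of $M$ at all singular points $q$ of $D$, with exceptional curves $E_q$. The strict transform $\hat D$ is smooth, and
$$\Delta=\hat D+\sum_{q\notin Z(\Theta)}E_q$$
has simple normal crossings. Let $O$ be the smooth orbifold with underlying surface $\hat M$ and order $2$ along $\Delta$. The meridian of $E_q$ is $z_q$, so $\pi_1^{orb}(O)=\Pi$.

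Consider the orbifold vector bundle $V=(TO)^{\oplus3}\oplus\cO^{\oplus3}$, of rank $9$. Its projectivization $\P(V)$ is a smooth orbifold of dimension $10$ with fundamental group $\Pi$. A nontrivial element of a local group of $O$ is an involution, and both of its eigenspaces in $V$ have dimension at least $3$. So the orbifold locus of $\P(V)$ has codimension at least $4$. Let $Y$ be the underlying variety of $\P(V)$, and $Y^\circ\subset Y$ the complement of the orbifold locus. Then $Y^\circ$ is smooth and $\pi_1(Y^\circ)=\Pi$. Define $O',V',Y'$ in the same way from $\Theta'$.

Let $\xi$ be the class of $\cO_{\P(V)}(1)$. The local groups have exponent $2$, so $2\xi$ descends to a line bundle on $Y$, which is ample relative to $\hat M$. Choose $a$ such that $H=aC-\sum_qE_q$ is ample on $\hat M$. Then choose $b$ and $c$ so large that
$$\cN=c(2\xi+bH)$$
is very ample on $Y$ and the $\Q$-Cartier divisor $K_Y+8\cN$ is ample. Use the same $a,b,c$ for $Y$ and $Y'$.

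Let $S\subset Y$ be the intersection of eight general members of $|\cN|$, and define $S'\subset Y'$ likewise. Then $S$ is a smooth surface contained in $Y^\circ$, and $K_S$ is ample by adjunction. Let $Y_C\subset Y$ be the preimage of $C$. It is smooth in $Y^\circ$, since $C$ is transverse to $D$. So $F=S\cap Y_C$ is smooth, and $(S,F)$ is a polarized surface. The same applies to $(S',F')$.

1. This is Theorem \ref{thm:lef}(1) for $Y^\circ$ and its counterpart in $Y'$.

2. The class $K_Y+8\cN$ has odd degree $16c-9$ on a projective line in a general fiber of $Y\to M$. By Theorem \ref{thm:lef}(1) for $Y^\circ\sm Y_C$, this line is homotopic to a sphere in $S\sm F$. The degree of $K_S$ on that sphere is odd, and hence so is its self-intersection.

3. We compute in rational cohomology. We have $[S]=\cN^8$, and the total Chern class of $S$ is the restriction of
$$c(TO)\,c(V\otimes\cO(1))\,(1+\cN)^{-8}.$$
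Integrating over the fibers of $\P(V)\to O$ expresses $c_1^2(S)$ and $c_2(S)$ as linear combinations of
$$c_1(O)^2,\quad c_2(O),\quad c_1(O)\cdot H,\quad H^2,$$
with coefficients depending only on $b$ and $c$. Here $c_1(O)=-(K_{\hat M}+\Delta/2)$, and $c_2(O)$ is the orbifold Euler characteristic.

The divisors defining $O$ and $O'$ are $\Delta_0+E_{p_n}$ and $\Delta_0+E_{p_{n-1}}$, with a common $\Delta_0$. Each of $E_{p_n}$, $E_{p_{n-1}}$ is a rational $(-1)$-curve of $H$-degree $1$ which meets $\Delta_0$ transversally in three points. So the four numbers are the same for $O$ and $O'$. Hence $S$ and $S'$ have the same Chern numbers.

4. The orbifolds $O$ and $O'$ coincide near $C$. So $Y_C$, with its line bundle $\cN$, is common to $Y$ and $Y'$. Consider the $8$-tuples of sections of $\cN$ on $Y_C$ whose common zero set misses the orbifold locus and is cut out transversally. They form a Zariski open, hence connected, set. Both $F$ and $F'$ are such zero sets, so they are isotopic in $Y_C$.
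\end{proof}

The next proposition holds whether or not $J=1$. This is what will make the number of stabilizations computable.

\begin{prop}\label{prop:stable}
There exist a homomorphism $\psi:L\to\pi_1(S\sm F)$, disjoint framed circles in $S\sm F$ representing the elements $\psi(x_i)$, $i\in I$, and an integer $k\ge0$ with the following property. If $S^+$ is the result of surgery on these circles, then there is a diffeomorphism of pairs
\begin{equation}\label{eq:stable}
\big(S^+\#k\SxS,\,F\big)\cong\big(S'\#(k+|I|)\SxS,\,F'\big).
\end{equation}
\end{prop}
\begin{proof}
Let $M_0$ be the complement of a thin open tubular neighborhood of $C$. Its preimages $A\subset S$ and $A'\subset S'$ are the exteriors of $F$ and $F'$.

The meridian of $C$ has infinite order in $\pi_1(M_0)$. Indeed, the section defining $C$ maps $M_0$ to the complement of the zero section in $\cO(C)$. It takes the meridian to the generator of the fundamental group of the fiber, which injects because $\pi_2(M)=0$.

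By Lemma \ref{lem:central}, both $\pi_1(A)\to\Pi$ and $\pi_1(M_0)\to\Ga$ have kernels generated by meridians, and $f$ takes one meridian to the other. So $f_*:\pi_1(A)\to\pi_1(M_0)$ is onto, and its kernel maps isomorphically to the kernel of $\Pi\to\Ga$. In the same way, $f'_*:\pi_1(A')\to\pi_1(M_0)$ is an isomorphism.

Proposition \ref{prop:Pi}(1) now gives $\psi:L\to\pi_1(A)$, whose image normally generates $\ker f_*$. Let $A^+$ be obtained from $A$ by surgery, with any framings, on circles representing the $\psi(x_i)$. The map $f$ extends over the trace of the surgery. This gives a map $A^+\to M_0$ inducing an isomorphism on $\pi_1$. By general position, $A^+$ still contains an odd sphere.

The normal bundles of $F$ and $F'$ are pulled back from that of $C$. By Lemma \ref{lem:twins}(4), $\phi$ lifts to an isomorphism of circle bundles $\partial A\to\partial A'$ which commutes up to homotopy with the maps to $M_0$. After a homotopy in a collar we get a map
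$$A^+\cup_\phi(-A')\to M_0\to K(\pi_1(M_0),1).$$
It kills the fundamental class, since $H_4(M_0)=0$. By additivity, the source has signature $\sigma(S)-\sigma(S')=0$.

Theorem \ref{thm:kreck} gives a diffeomorphism $A^+\#k\SxS\to A'\#k'\SxS$. It extends over the disk bundles, because it is a bundle map on the boundary. Finally, $\chi(S^+)=\chi(S')+2|I|$, so $k'=k+|I|$.
\end{proof}

\section{Absorbing the stabilization}\label{sec:absorb}

Let $(S,F)$ be a polarized surface and $\cL=\cO(F)$. For a section $\sigma$ of $\cL^{2m}$ with smooth zero divisor, let
$$T_m=\{y^2=\sigma\}\subset\cL^m$$
be the associated double cover of $S$. Its diffeomorphism type does not depend on $\sigma$. Its canonical class is the pull-back of $K_S+mF$, hence is ample. By Lemma \ref{lem:central}(2), $\pi_1(T_m)\cong\pi_1(S)$.

\begin{prop}\label{prop:absorb}
Let $(S,F)$ and $(S',F')$ be any polarized surfaces, and let $N\ge1$. Suppose that the pairs $(S\#N\SxS,F)$ and $(S'\#N\SxS,F')$ are diffeomorphic. Then $T_m$ and $T'_m$ are homeomorphic for all $m\ge7N$.
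\end{prop}
\begin{proof}
The equation $y^2=\sigma$ defines a smooth 4-manifold for every $C^\infty$ section $\sigma$ of $\cL^{2m}$ which is transverse to zero. A path of such sections does not change the diffeomorphism type.

\medskip
{\bf Step 1 (Moving the branch curve close to $F$).} Let $s$ be the section of $\cL$ defining $F$. Identify a closed tubular neighborhood $U$ of $F$ with a disk bundle in $\cL|_F$, and $\cL|_U$ with the pull-back of $\cL|_F$, so that $s$ becomes the tautological section $t$. Let $\beta$ be a cut-off function of $|t|$, equal to $1$ near $F$ and to $0$ near $\partial U$.

Let $g$ be a general holomorphic section of $\cL^{2m}$. Its restriction $g_0=g|_F$ has $2mF^2$ simple zeros. For small $\eps>0$ consider the sections
$$s^{2m}-\eps\big((1-\lambda)g+\lambda\beta g_0\big),\qquad 0\le\lambda\le1.$$
Their zeros lie in the region $|t|=O(\eps^{1/2m})$. Substitute $t=\eps^{1/2m}u$ and divide by $\eps$. As $\eps\to0$, the sections converge in $C^1$ on this region to $u^{2m}-g_0$, which is transverse to zero. So they are all transverse to zero for small $\eps$, and we may use $\sigma=s^{2m}-\eps\beta g_0$. Consequently
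\begin{equation}\label{eq:pieces}
T_m=A_+\cup W\cup A_-.
\end{equation}
Here $A_\pm=\{y=\pm s^m\}$ are two copies of the exterior $A$ of $F$, and
$$W=\{y^2=t^{2m}-\eps\beta g_0\}$$
is the part lying over $U$.

\medskip
{\bf Step 2 ($W$ depends only on the normal bundle).} We may deform $g_0$ through smooth sections of $\cL^{2m}|_F$ with nondegenerate positive zeros, keeping $\eps$ small. We claim that the space of these sections is connected.

Indeed, an isotopy of $F$, lifted to the bundle, moves the zeros of one section to those of another. After a further deformation the two sections agree near their zeros. Their ratio is then a map $F\to\C^*$, which has a class in $H^1(F;\Z)$. Dragging one zero around a loop changes this class by the Poincar\'e dual of the loop, up to sign. So we can make the class vanish, and then deform the ratio to $1$. This proves the claim.

By uniqueness of tubular neighborhoods, we may assume that the given diffeomorphism of pairs restricts to a unitary isomorphism of disk bundles $U\to U'$. By the claim, we may use corresponding sections $g_0$ on $F$ and $F'$. Thus
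$$T'_m=A'_+\cup W\cup A'_-$$
with the same $W$, and there are diffeomorphisms
\begin{equation}\label{eq:sides}
A_\pm\#N\SxS\to A'_\pm\#N\SxS
\end{equation}
which restrict to the identity on $\partial W$.

\medskip
{\bf Step 3 (Splitting $W$).} Since $2mF^2\ge14N$, we can choose $g_0$ to have the form $x^7-\eta$, in a local coordinate and trivialization, on each of $2N$ disjoint disks in $F$. Here $\eta\ne0$ is as small as we like, independently of $\eps$. Over each disk, $W$ contains the Milnor fiber of $y^2-t^{2m}+\eps x^7$. Adding a small multiple of $t^3$ deforms this singularity to $y^2+t^3+x^7$, so its Milnor fiber contains $\Phi$.

Hence the interior of $W$ contains $2N$ disjoint copies of $\Phi$. Let $W_0$ be obtained by replacing each of them by $\Phi_0$. By Theorem \ref{thm:freedman} and \eqref{eq:pieces}, $T_m$ is homeomorphic to
$$(A_+\cup W_0\cup A_-)\#2N\SxS.$$
The manifold in parentheses is connected. So we can move $N$ of the summands into $A_+$ and the other $N$ into $A_-$. Do the same for $T'_m$. The maps \eqref{eq:sides} and the identity of $W_0$ now give a homeomorphism $T_m\to T'_m$.
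\end{proof}

\begin{rem}
Topological surgery is not known to work in dimension four for groups such as $\Ga$. The proof above uses it only inside the simply connected manifold $\Phi$.
\end{rem}

\section{Proof of Theorem \ref{main}}

Given $G$, compute the system $\cP$ of Proposition \ref{prop:groups}, the arrangement of Theorem \ref{thm:arr}, and presentations of $L$, $\Ga$ and $\Pi$ (Lemma \ref{lem:compute}). A {\em certificate} consists of:

(a) polarized surfaces $(S,F)$ and $(S',F')$ defined over $\overline\Q$;

(b) isomorphisms $\pi_1(S)\cong\Pi$ and $\pi_1(S')\cong\Ga$;

(c) an odd sphere in $S\sm F$;

(d) a homomorphism $\psi:L\to\pi_1(S\sm F)$, and disjoint framed circles in $S\sm F$ representing the elements $\psi(x_i)$, $i\in I$;

(e) an integer $k\ge0$ and a PL equivalence of pairs \eqref{eq:stable}.

\noindent We record (c)--(e) by simplicial data on subdivisions of the computed triangulations. All the conditions are verifiable in the sense of \S\ref{sec:alg}, so certificates can be enumerated.

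A certificate exists. Over $\C$, Lemma \ref{lem:twins} and Proposition \ref{prop:stable} provide the data. Each of the two polarized surfaces is defined over a finitely generated $\overline\Q$-subalgebra of $\C$. So it is a fiber of a smooth family of polarized surfaces over an irreducible $\overline\Q$-variety. A fiber over a $\overline\Q$-point is diffeomorphic to it as a pair, and (b)--(e) depend only on the diffeomorphism types.

The algorithm searches until it finds some certificate. It sets $N=k+|I|$ and $m=7N$, chooses smooth branch curves in $|2mF|$ and $|2mF'|$, and returns the double covers $T=T_m$ and $T'=T'_m$. By \S\ref{sec:absorb}, their canonical classes are ample, $\pi_1(T)\cong\Pi$ and $\pi_1(T')\cong\Ga$. This gives Parts 1 and 2.

Suppose that $J=1$. Then $L$ is trivial, so the circles in (d) are null-homotopic in $S\sm F$. By (c),
$$(S^+,F)\cong\big(S\#|I|\SxS,\,F\big).$$
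Now (e) is the hypothesis of Proposition \ref{prop:absorb}. So $T$ is homeomorphic to $T'$, which is Part 3.

Suppose that $J\ne1$. Then every generator is nontrivial in $L$, and $\Pi$ contains an element of order $2$ by Proposition \ref{prop:Pi}(2). This is Part 4. \qed

\section{Corollaries of Theorem \ref{main}}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Fix a curve $C_2$ of genus $2$ over $\overline\Q$, and consider $T\times C_2^{d-2}$ and $T'\times C_2^{d-2}$. If $J=1$, they are homeomorphic. If $J\ne1$, exactly one of their fundamental groups has torsion. With Theorem \ref{thm:slofstra} this proves Parts 1--3. The last assertion follows, since presentations of the fundamental groups can be computed.

For Part 4 it suffices to show that $T\times C_2$ and $T'\times C_2$ are diffeomorphic when $J=1$. By a {\em reduction} on a topological manifold we mean a homotopy class of lifts of its stable tangent bundle from $BTOP$ to $BPL$. Recall that $TOP/PL=K(\Z_2,3)$ \cite{KS}.

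Return to Step 3 of Proposition \ref{prop:absorb}. The Kirby--Siebenmann invariant of $\Phi_0$ equals that of $\Phi$, which is zero. So the reduction given by a smooth collar of $\partial\Phi_0$ extends over $\Phi_0$. Form the connected sum in Theorem \ref{thm:freedman} inside this collar. The homeomorphism $\Phi\to\Phi_0\#\SxS$ preserves the reductions relative to the boundary, because
$$H^3(\Phi,\partial\Phi;\Z_2)\cong H_1(\Phi;\Z_2)=0.$$
The other maps used in Step 3 can be taken to be the identity on the copies of $\Phi_0$ minus their collars, and smooth elsewhere. So the homeomorphism $T\to T'$ preserves the reductions.

By the classification theorem of \cite{KS}, its product with the identity of $C_2$ is isotopic to a PL homeomorphism. Smooth 6-manifolds which are PL homeomorphic are diffeomorphic \cite{HM}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:einstein}]
By the theorem of Aubin and Yau \cite{Au, Ya}, the surfaces $T$ and $T'$ carry K\"ahler--Einstein metrics. Their triangulations can be computed.
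\end{proof}

Our homeomorphism $T\to T'$ comes from Freedman's theorem, and there is no reason for it to be smoothable. Also, all our fundamental groups map onto lattices. Two questions therefore remain open here.

\begin{question}
Is the diffeomorphism problem solvable for smooth projective surfaces? Is there an algorithm which decides whether a smooth projective surface is simply connected?
\end{question}

The second question would have a positive answer if every nontrivial projective group had a nontrivial finite quotient. Hu and Wu \cite{HW} have recently constructed projective groups without such quotients.

\medskip
{\bf Earlier results.} Every finitely presented group is the fundamental group of a closed symplectic 4-manifold \cite{Go} and of a compact complex threefold \cite{Ta, PP}. In those classes the isomorphism problem for fundamental groups is thus the general one, but these constructions do not give K\"ahler manifolds. In the other direction, simply connected projective surfaces are classified up to homeomorphism by their intersection forms \cite{FQ}, and Hambleton and Kreck \cite{HK} applied cancellation of $S^2\times S^2$ to algebraic surfaces with finite fundamental group. Proposition \ref{prop:absorb} takes the place of such a cancellation theorem, and makes no assumption on the fundamental group.

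\end{document}
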